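\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openprob}[theorem]{Open Problem}
\numberwithin{equation}{section}
\newcommand\cU{\mathcal U}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\reals{\mathbb R}
\newcommand\Ex{\mathbb E}
\newcommand\ones{\mathbf 1}
\newcommand\Ze{\mathbf e}
\newcommand\Rot{\mathrm{Rot}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\ket[1]{|#1\rangle}

\title{The quantum query complexity of mixing\\ on graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random walk with relaxation time $t$ on a regular graph with $N$ vertices gives an
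almost uniform vertex after $O(t\log N)$ steps. Richter [\emph{Phys. Rev. A}
76:042306, 2007] conjectures that quantum walks reduce this to $O(\sqrt t\log N)$.
We show that no black-box quantum algorithm achieves this. For graphs of bounded
degree, we prove that the number of quantum queries needed is
$\min\{t,\,N^{1/5}t^{2/5},\,N\}$, up to logarithmic factors. The algorithm uses the
Chebyshev recurrence for a product of two reflections, together with a new estimate
for electric flow sampling. The lower bound comes from subdivided pairs of random
expanders.

\vspace{5pt}
\noindent\textit{Keywords: quantum walk, mixing time, Chebyshev polynomials, query complexity}

\noindent\textit{Mathematics Subject Classifications 2020: 05C81, 05C50, 68Q12, 60J10}
\end{abstract}

\tableofcontents

\section{Introduction}

Random walks are a standard way to sample from a large set that can only be explored
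locally. Quantum walks give a quadratic speed-up for detecting marked vertices
\cite{Sze}, and it has been asked since \cite{AAKV} whether they do the same for
sampling. Suppose that the walk on a regular graph with at most $N$ vertices has
spectral gap at least $1/t$. Richter \cite{Ric} conjectured that $O(\sqrt t\log N)$
quantum steps suffice to sample an almost uniform vertex, and proved a bound of this
form for tori. Speed-ups are also known for slowly varying sequences of chains
\cite{WocAbe} and for special distributions \cite{DunBri}. For all graphs of bounded
degree, the best bounds that we know of are the classical $O(t\log N)$, the bound
$\widetilde O((Nt)^{1/3})$ of Apers \cite{Ape}, and the lower bound
$\Omega(\sqrt t)$ given by a cycle. There are known obstacles to preparing the uniform
\emph{superposition} \cite{AhaTaS}, but they do not apply to a single classical sample.

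The walks in this paper are products of two reflections. Guo and Schmeits
\cite{GuoSch} show that the $j$th power of such a product, compressed to one of the
two reflecting subspaces, is the $j$th Chebyshev polynomial of a Hermitian matrix.
They use this to study perfect state transfer on maps. (Closely related identities
appear in \cite{Sze,ApeSar}.) The subspaces are arbitrary, so we may choose them to
depend on the part of the graph that has already been seen. We use this freedom to
transfer a state onto the uniform superposition, and we use the recurrence a second
time to certify that the transfer took place.

Our results are the following. Let $\mathsf Q(N,t)$ be the number of quantum queries
needed to sample an almost uniform vertex; the definition is in Section
\ref{sec:prelim}. Theorems \ref{thm:upper} and \ref{thm:lower} show that
\[
\mathsf Q(N,t)=\widetilde\Theta\bigl(\min\{t,\ N^{1/5}t^{2/5},\ N\}\bigr).
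\]
Thus, if $N\ge t^3$, quantum algorithms save at most a logarithmic factor in the worst
case, and the conjecture is false for every algorithm that treats the graph as a black
box. If $N^{1/3}<t<N^2$, our algorithm improves the exponent of both earlier upper
bounds; see Table \ref{tab:exp}. We count only queries, and we make no claim about the
number of other gates used by the algorithm.

\begin{table}[ht]
\centering
\begin{tabular}{lcccc}
\hline
relaxation time $t$ & $N^{1/3}$ & $N^{1/2}$ & $N$ & $N^2$\\
\hline
earlier lower bound & $N^{1/6}$ & $N^{1/4}$ & $N^{1/2}$ & $N$\\
earlier upper bound & $N^{1/3}$ & $N^{1/2}$ & $N^{2/3}$ & $N$\\
$\mathsf Q(N,t)$ & $N^{1/3}$ & $N^{2/5}$ & $N^{3/5}$ & $N$\\
\hline
\end{tabular}
\caption{The cost of sampling, up to logarithmic factors.\label{tab:exp}}
\end{table}

Several of our tools come from earlier work. Starting a quantum walk from a set of
seeds is the idea of \cite{Ape}, and measuring its cost by an electric energy goes back
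to \cite{Bel}. Electric flow sampling is due to Apers and Piddock \cite{ApePid}, and is
combined with transducers in \cite{ApeRolZha}. The new point in the algorithm is Theorem
\ref{thm:energy}, which says that a long run of this process produces seeds of low
energy. The lower bound uses compressed oracles \cite{Zha19,DFMS} and interpolation in
the reciprocal of the number of vertices \cite{ACL,Zha12,CGTV}. We prove the versions
that we need.

The paper is arranged in the following way. Section \ref{sec:prelim} describes the
model. In Section \ref{sec:cheb}, we use the Chebyshev recurrence to sample from seeds
of low energy, and in Section \ref{sec:elfs} we show how to find such seeds. These are
combined in Section \ref{sec:upper}. In Section \ref{sec:lower}, we construct families
of graphs on which the resulting bound is tight. Some open problems are collected in
Section \ref{sec:open}.

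\section{Preliminaries}\label{sec:prelim}

In this section, we define the sampling problem and recall a method for turning
identities between inner products into algorithms. We fix an integer $d\ge6$, on which
implied constants may depend. The notation $\widetilde O$ hides powers of $\log(Nt)$,
where $N,t\ge2$.

Let $\cU=\{0,1\}^m$ be a set of \textsl{names}. A $d$-regular multigraph on $\cU$ is
given by its \textsl{rotation map}, an involution $\Rot$ of the set of \textsl{arcs}
$\cU\times[d]$. We write $y^i$ for the first coordinate of $\Rot(y,i)$. Fixed arcs are
loops, so graphs of smaller degree are included by padding. A \textsl{query} is the
unitary $\ket{a,z}\mapsto\ket{a,z\oplus\Rot(a)}$, where $a$ is an arc. A controlled
query costs one query, since a uniform superposition over $z$ is left unchanged.

Let $S$ be the permutation matrix of $\Rot$, which can be applied with two queries.
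Let $V$ be the isometry with $V\Ze_y=d^{-1/2}\sum_i\Ze_{(y,i)}$. Then $P=V^TSV$ is the
transition matrix of the random walk, and we put $L=I-P$.

An algorithm is given a name $o$. Let $X$ be the component containing $o$. We promise
that $|X|\le N$ and that the \textsl{relaxation time} is at most $t$; that is,
\begin{equation}\label{eq:gap}
\ip{h}{Lh}\ge\|h\|^2/t\qquad\text{for all $h\in\reals^X$ orthogonal to $\ones$.}
\end{equation}
The output must be within total variation distance $1/10$ of the uniform distribution
on $X$. We let $\mathsf Q(N,t)$ be the least number of queries that suffices for every
$m$. As usual in Markov chain sampling, the set $X$ is not known in advance.

Put $\lambda=1/t$ and define the \textsl{Green matrix} $G=(L+\lambda I)^{-1}$. It is
symmetric and $G\succeq I/3$. The matrix $\lambda G$ is stochastic, and its eigenvalues
on $\reals^X\cap\ones^\perp$ lie in $(0,1/2]$. The \textsl{energy} of a vector $\sigma$
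is $\sigma^TG\sigma$.

The following lemma is due to Belovs and Yolcu \cite{BelYol}; see also \cite{BJY}. We
use it for both the upper and the lower bound.

\begin{lemma}\label{lem:convert}
Let $(O_z)$ be a finite family of unitaries, let $\Psi_z$ be unit vectors, and let $u_z$
be vectors on which $O_z$ acts as $O_z\otimes I$. Suppose that, for all $z,z'$,
\begin{equation}\label{eq:gram}
1-\ip{\Psi_z}{\Psi_{z'}}=\ip{u_z}{u_{z'}}-\ip{O_zu_z}{O_{z'}u_{z'}}.
\end{equation}
Then an algorithm with $T$ controlled uses of $O_z$ reproduces any given measurement of
$\Psi_z$ to within total variation distance $2\|u_z\|/\sqrt T$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$. By \eqref{eq:gram}, the families $e\oplus O_zu_z$ and
$\Psi_z\oplus u_z$ have the same Gram matrix, so one unitary $W$ maps the first to the
second. Take $T$ copies of the first summand. At step $j$, apply $O_z$ to the last
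summand and then $W$ to the $j$th and last summands. This maps
$T^{-1/2}(e\oplus\dots\oplus e\oplus u_z)$ to
$T^{-1/2}(\Psi_z\oplus\dots\oplus\Psi_z\oplus u_z)$. Replacing $u_z$ by $0$ in both
vectors causes an error of norm at most $2\|u_z\|/\sqrt T$.
\end{proof}

\section{Sampling with two reflections}\label{sec:cheb}

In this section, we show that a known probability vector of low energy can be converted
into a uniform sample. We begin with the Chebyshev recurrence, where $T_j$ denotes the
Chebyshev polynomial of the first kind.

\begin{theorem}\cite[Theorem 4.1]{GuoSch}\label{thm:cheb}
Let $V'$ be a real isometry and $S'$ a real symmetric involution. Put
$U=S'(2V'V'^T-I)$ and $B=V'^TS'V'$. Then $V'^TU^jV'=T_j(B)$ for all $j\ge0$.\qed
\end{theorem}

Let $\Phi_k=\frac1k\sum_{j<k}T_j$. Given a state $h$, we can apply $U^j$ to $V'h$,
controlled on a uniform superposition of $j=0,\dots,k-1$. We then test that the control
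is still in that superposition and that the state lies in the range of $V'$. By Theorem
\ref{thm:cheb}, the unnormalized state on success is $\Phi_k(B)h$. We call this
\textsl{applying $\Phi_k(B)$}; it uses $S'$ fewer than $k$ times. Since
$|\sum_{j<k}\cos j\theta|\le1/|\sin(\theta/2)|$, we have
\begin{equation}\label{eq:fejer}
\Phi_k(1)=1,\qquad \Phi_k(x)^2\le\frac{2}{k^2(1-x)}\quad(-1\le x<1).
\end{equation}

\begin{proposition}\label{prop:seed}
Suppose we are given a probability vector $\sigma$ on $X$ and numbers $\cE>0$ and
$0<\eta<1$. With $O\bigl((\sqrt{N\cE}+\sqrt t)\log^2(N/\eta)\bigr)$ queries, we can
simulate, to within total variation distance $\eta$, a procedure that either reports
failure or returns an exactly uniform vertex of $X$. If $\sigma^TG\sigma\le\cE$, then
this procedure fails with probability at most $1/100$.
\end{proposition}

\begin{proof}
Let $n=|X|$ and $u=\ones/\sqrt n\in\reals^X$, and let $\nu\le N$ be a power of two. We
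add one coordinate $*$ to the vertex space and define
\[
V'(h,h_*)=\Bigl(\frac{Vh}{\sqrt2},\frac{h}{\sqrt2},h_*\Bigr),\qquad
S'=S\oplus(I-2\xi\xi^T),\qquad
\xi=\frac{1}{\sqrt Z}\Bigl(\sqrt2\sigma,-\frac1{\sqrt\nu}\Bigr),
\]
where $Z=2\|\sigma\|^2+1/\nu$. The matrix $B=V'^TS'V'$ preserves
$\reals^X\oplus\reals$, and we work in this space.

An \textsl{attempt} consists of three steps. First, apply $\Phi_k(B)$ to $\Ze_*$, with
$k=\lceil15\sqrt{1+7N\cE}\,\rceil$, and test that the result is orthogonal to $\Ze_*$.
Next, apply $\Phi_{k'}(P)$ a total of $r$ times, with $k'=\lceil\sqrt{8t}\,\rceil$.
Finally, if every test has succeeded, measure the vertex. By \eqref{eq:gap} and
\eqref{eq:fejer}, the vector measured is $\alpha u+\zeta$, where
$\alpha=\ip{(u,0)}{\Phi_k(B)\Ze_*}$ and $\|\zeta\|\le2^{-r}$. Hence the attempt is within
$3\cdot2^{-r}$ of returning a uniform vertex with probability $\alpha^2$ and failing
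otherwise. This holds whatever the energy of $\sigma$.

Now assume that $\sigma^TG\sigma\le\cE$ and $\nu\le n\le2\nu$. The quadratic form of
$I-B$ is
\[
\cD(h,h_*)=\frac12\ip{h}{Lh}+\frac2Z\Bigl(\ip{\sigma}{h}-\frac{h_*}{\sqrt\nu}\Bigr)^2.
\]
Its kernel is spanned by $(\ones,\sqrt\nu)$, and the projection of $\Ze_*$ onto the
kernel is $\psi=\frac{\sqrt\nu}{n+\nu}(\ones,\sqrt\nu)$. Let $\bar h$ be the mean of $h$.
By Cauchy--Schwarz and \eqref{eq:gap},
\[
(\ip{\sigma}{h}-\bar h)^2\le\cE\,\ip{h-\bar h\ones}{(L+\lambda I)(h-\bar h\ones)}
\le2\cE\ip{h}{Lh}.
\]
Since $\|\sigma\|^2\le3\cE$, a second use of Cauchy--Schwarz gives
\[
\ip{\Ze_*-\psi}{(h,h_*)}^2=\frac{n^2\nu}{(n+\nu)^2}\Bigl(\frac{h_*}{\sqrt\nu}-\bar h\Bigr)^2
\le\nu\Bigl(\frac Z2+4\cE\Bigr)\cD(h,h_*)\le(1+7N\cE)\,\cD(h,h_*).
\]
Thus $\ip{\Ze_*-\psi}{(I-B)^+(\Ze_*-\psi)}\le1+7N\cE$, where $+$ denotes the
pseudo-inverse. By \eqref{eq:fejer}, we obtain $\|\Phi_k(B)\Ze_*-\psi\|\le1/10$. As
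$\ip{(u,0)}{\psi}=\sqrt{n\nu}/(n+\nu)\ge\sqrt2/3$, it follows that $\alpha\ge1/3$.

We make $40$ attempts for each $\nu$, with $r$ a sufficiently large multiple of
$\log(N/\eta)$, and return the first success. Since $(8/9)^{40}<1/100$, the result
follows.
\end{proof}

\section{Electric flow sampling}\label{sec:elfs}

In this section, we describe a process that simulates one step of the chain
$\lambda G$. We show that $K$ steps of the process cost $O(\sqrt{Kt})$ queries, and that
a run which lasts for $K$ steps gives seeds for Proposition \ref{prop:seed}.

For a vertex $x$, let
\[
g_x=G\Ze_x,\qquad R_x=G(x,x),\qquad m_x(y)=\frac{g_x(y)^2}{2R_x},\qquad
E_x=\sum_ym_x(y).
\]
Note that $1/3\le R_x\le t$. On the space with a coordinate for each arc and each
vertex, put $\widetilde S=S\oplus(-I)$, and let
$\widetilde Vh=(Vh,\sqrt{\lambda/2}\,h)$. Then
$\widetilde V^T(I-\widetilde S)\widetilde V=L+\lambda I$. The \textsl{flow} from $x$ is
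$f_x=(I-\widetilde S)\widetilde Vg_x$. It satisfies
\begin{equation}\label{eq:flow}
\widetilde Sf_x=-f_x,\qquad \widetilde V^Tf_x=\Ze_x,\qquad \|f_x\|^2=2R_x,
\end{equation}
and its entries are $f_x(y,i)=(g_x(y)-g_x(y^i))/\sqrt d$ and
$f_x(y)=\sqrt{2\lambda}\,g_x(y)$.

A \textsl{step} from $x$ chooses a coordinate with probability proportional to the
square of the entry of $f_x$. If this is an arc $(y,i)$, we move to $y$. If it is a
vertex $y$, a fair coin decides whether we move to $y$ or \textsl{halt} at $y$. Let
$X_0=x,X_1,\dots$ be the vertices from which steps are taken; sums over $j$ will include
only those $X_j$ that exist. This is the process of \cite{ApePid}, with a sink attached
to every vertex, and the next lemma is a form of their coupling with the random walk.

\begin{lemma}\label{lem:occupation}
We have $\Ex_x\sum_jm_{X_j}=g_x$. In particular, $\Ex_x\sum_jE_{X_j}=t$, and the halting
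vertex has distribution $\lambda g_x$.
\end{lemma}

\begin{proof}
Write $g=g_x$ and $\Gamma(y)=\frac1d\sum_i(g(y)-g(y^i))^2$. A step from $x$ halts at $y$
with probability $\lambda m_x(y)$, and moves to $y$ with probability
$\Pi(x,y)=\lambda m_x(y)+\Gamma(y)/(2R_x)$. With products of vectors taken entrywise,
$L(g^2)=2gLg-\Gamma$ and $Lg=\Ze_x-\lambda g$. Hence
\[
(L+\lambda I)m_x=\Ze_x-\Pi(x,\cdot).
\]
If $M$ is the matrix with rows $m_x$, this says that $G=M+\Pi G$. Every row sum of $\Pi$
is less than $1$, so $G=\sum_j\Pi^jM$. The three claims follow.
\end{proof}

Next, we implement the process with the two reflections. Transducers for electric flow
sampling are studied in \cite{ApeRolZha}; we give a direct construction of the one that
we need.

\begin{lemma}\label{lem:implement}
The first $K$ steps of the process, from a given vertex, can be sampled to within total
variation distance $\eta$ using $O(\sqrt{Kt}/\eta^2)$ queries.
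\end{lemma}

\begin{proof}
For $R>0$, let $\chi(R)$ be the function $s\mapsto e^{-Rs}$ in $L^2(0,\infty)$, so that
$\ip{\chi(R)}{\chi(R')}=1/(R+R')$. Only finitely many values of $R$ occur. Let
$a=\sqrt{t/K}$, and define
\[
c_x=\widetilde Vg_x-\tfrac12f_x,\qquad \phi_x=f_x\otimes\chi(R_x),\qquad
u_x=\frac{c_x+af_x}{\sqrt{2a}}\otimes\chi(R_x).
\]
By \eqref{eq:flow}, $\phi_x$ is a unit vector. The vector
$c_x=\frac12(I+\widetilde S)\widetilde Vg_x$ is fixed by $\widetilde S$, and
$\|c_x\|\le\|g_x\|$. Hence $\|u_x\|^2\le E_x/(2a)+a/2$.

Let primes refer to a second rotation map on $\cU$. Since $\widetilde V$ does not depend
on the rotation map, \eqref{eq:flow} gives $\ip{\widetilde Vg_x}{f'_x}=R_x$ and
$\ip{f_x}{\widetilde Vg'_x}=R'_x$. Therefore
\begin{equation}\label{eq:onestep}
\ip{u_x}{u'_x}-\ip{\widetilde Su_x}{\widetilde S'u'_x}
=\frac{\ip{c_x}{f'_x}+\ip{f_x}{c'_x}}{R_x+R'_x}
=\frac{R_x+R'_x-\ip{f_x}{f'_x}}{R_x+R'_x}=1-\ip{\phi_x}{\phi'_x}.
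\end{equation}

We now define states $\Psi_j=\bigoplus_\omega\gamma_\omega$, where $\omega$ runs over the
possible records of the first $j$ steps, coin tosses included, and
$\|\gamma_\omega\|^2$ is the probability of $\omega$. Let $\Psi_0=1$. To obtain
$\Psi_{j+1}$, leave the halted records unchanged. For every other record, with current
vertex $x$, replace $\gamma_\omega$ by $\gamma_\omega\otimes\phi_x$ and split this vector
according to the coordinate of $f_x$ and the coin. The splitting is an isometry that does
not depend on the rotation map.

Let $u$ be the direct sum of the vectors $\gamma_\omega\otimes u_x$, over all $j<K$ and
all records $\omega$ of $j$ steps that have not halted. Multiply \eqref{eq:onestep} by
$\ip{\gamma_\omega}{\gamma'_\omega}$ and sum over these records. The sum telescopes to
\eqref{eq:gram}, for the states $\Psi_K$ and the unitaries $\widetilde S$. By Lemma
\ref{lem:occupation}, $\|u\|^2\le t/(2a)+Ka/2=\sqrt{Kt}$. We apply Lemma
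\ref{lem:convert} and measure the record.
\end{proof}

To estimate the energy of a run, we need two more lemmas.

\begin{lemma}\label{lem:resistance}
If $|X|\ge\sqrt t$, then $R_x^2\le16dE_x$ for all $x\in X$.
\end{lemma}

\begin{proof}
Write $g=g_x$ and $R=R_x$. For a set $A=\{y:g(y)>s\}$, we have $\sum_{y\in A}(Lg)(y)\le1$.
This sum is $1/d$ times the sum of the drops of $g$ along the arcs leaving $A$, and these
drops are all positive. So $g$ changes by at most $d$ along any edge. Hence $g\ge R/2$ on
the ball of radius $\lfloor R/(2d)\rfloor$ about $x$.

This ball has at least $R/(2d)$ vertices. This is clear if the ball is not all of $X$.
If it is, then $t=\sum_yg(y)\ge|X|R/2$, and so $R\le2|X|$. Thus $\|g\|^2\ge R^3/(8d)$, as
required.
\end{proof}

\begin{lemma}\label{lem:interaction}
For every $x\in X$,
\[
\Ex_x\sum_{j<K}\frac{G(x,X_j)}{R_{X_j}}\le2\ln(Kt)+3.
\]
\end{lemma}

\begin{proof}
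For $s>0$, let $h=\min(g_x,s)$ and $\mu=(L+\lambda I)h$. If $g_x(y)\le s$, then
$\mu(y)\ge((L+\lambda I)g_x)(y)\ge0$. Otherwise $\mu(y)\ge\lambda s$. Thus $\mu$ is
nonnegative, and its total mass is $\lambda\sum_yh(y)\le1$. Since $h=G\mu$,
Cauchy--Schwarz gives
\[
h(y)^2\le\sum_zG(y,z)^2\mu(z)=2R_y\ip{m_y}{\mu}.
\]
By Lemma \ref{lem:occupation}, it follows that
\[
\Ex_x\sum_j\frac{\min(g_x(X_j),s)^2}{R_{X_j}}\le2\ip{g_x}{\mu}=2h(x)\le2s.
\]
Integrate against $ds/s^2$ over $[1/K,t]$. For $0\le v\le t$, the integral of
$\min(v,s)^2/s^2$ is at least $v-1/K$. Since $R_y\ge1/3$, the terms $1/K$ contribute at
most $3$ in total.
\end{proof}

\begin{theorem}\label{thm:energy}
Suppose that $|X|\ge\sqrt t$, and let $z=\sum_{j<K}\Ze_{X_j}$. Then, for every $x\in X$,
\[
\Ex_x\,z^TGz=O\bigl(\sqrt{Kt}\,\log^2(Kt)\bigr).
\]
\end{theorem}

\begin{proof}
Partition $X$ into $J=O(\log t)$ classes, on each of which $R_y$ varies by a factor of at
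most $2$. Let $z_b$ be the restriction of $z$ to class $b$. As $G$ is positive definite
and has nonnegative entries,
\[
z^TGz\le J\sum_bz_b^TGz_b\le4J\sum_{i<K}R_{X_i}\sum_{i\le j<K}\frac{G(X_i,X_j)}{R_{X_j}}.
\]
By the Markov property and Lemma \ref{lem:interaction}, the expectation of the right side
is at most $4J(2\ln(Kt)+3)\,\Ex_x\sum_{i<K}R_{X_i}$. By Lemmas \ref{lem:occupation} and
\ref{lem:resistance},
\[
\Ex_x\sum_{i<K}R_{X_i}\le\Bigl(K\,\Ex_x\sum_iR_{X_i}^2\Bigr)^{1/2}\le\sqrt{16dKt}.\qedhere
\]
\end{proof}

\section{The sampling algorithm}\label{sec:upper}

We now combine the two previous sections. If the process usually halts quickly, then it
simulates the random walk at low cost. If it does not, then it provides seeds. Some care
is needed, because a run that is conditioned to halt quickly may be biased.

\begin{theorem}\label{thm:upper}
We have $\mathsf Q(N,t)=\widetilde O\bigl(\min\{t,N^{1/5}t^{2/5},N\}\bigr)$.
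\end{theorem}

\begin{proof}
The lazy random walk uses $O(t\log N)$ queries, and exploring all of $X$ uses $O(N)$. It
remains to prove the middle bound when $t\le N^2$. We first explore $X$ until we have
found $\lceil\sqrt t\,\rceil$ vertices. If $X$ is exhausted before this, then we can
sample exactly. So assume that $|X|\ge\sqrt t$, and let
\[
K=\lceil(N^2/t)^{1/5}\rceil,\qquad r=\lceil\log_2(100N)\rceil.
\]

A \textsl{trial} consists of $r$ runs of the process. The first starts at $o$, and each
of the others starts where the previous one halted. If some run has not halted after $K$
steps, then the trial ends and is \textsl{stuck}; it returns the probability vector
$\sigma=\frac1K\sum_{j<K}\Ze_{X_j}$ of that run. Otherwise it returns the last halting
vertex. Let $p$ be the probability of being stuck. Without truncation, the last halting
vertex would have distribution $(\lambda G)^r\Ze_o$, which is within $1/100$ of uniform.
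Hence the result of a trial is within $p+1/100$ of uniform.

By Theorem \ref{thm:energy} and Markov's inequality, there is an explicit number
\[
\cE=O\bigl(r\,t^{1/2}K^{-3/2}\log^2(Kt)\bigr)
\]
such that a trial is stuck with $\sigma^TG\sigma>\cE$ with probability at most $1/200$.

The algorithm performs $1000$ independent trials, and applies Proposition \ref{prop:seed}
to the vector returned by each stuck trial. If any of these calls succeeds, it outputs
the first vertex obtained. If none does, it performs one new trial and outputs the
result, or $o$ if that trial is stuck.

Suppose first that all subroutines are exact. A successful call gives a uniform vertex,
and the last trial is independent of the earlier ones. So if $p\le1/100$, the error is at
most $2/100$. If $p>1/100$, then each trial gives a vector of energy at most $\cE$ with
probability at least $1/200$. In this case the last trial is reached with probability at
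most $e^{-5}+1/100$, and the error is again at most $2/100$.

There are $O(r)$ calls to Lemma \ref{lem:implement} and Proposition \ref{prop:seed}.
Taking $\eta$ to be a small multiple of $1/r$ in each call keeps the total error below
$1/10$. The number of queries is
\[
\widetilde O\bigl(\sqrt{Kt}+\sqrt{Nt^{1/2}K^{-3/2}}+\sqrt t\bigr)
=\widetilde O(N^{1/5}t^{2/5}).\qedhere
\]
\end{proof}

\section{Families of hard examples}\label{sec:lower}

In this section, we show that Theorem \ref{thm:upper} is tight. Our examples consist of
two expanders joined by a few edges. An algorithm that makes few queries cannot tell such
a graph from a tree, and in a tree it cannot tell which edges lead to the other side.
Subdividing the edges then gives the remaining values of $N$ and $t$.

\subsection{Graphs with random names}

A \textsl{Schreier graph} $Y$ is a finite set $\Omega$, with a root $o$ and permutations
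$\pi_1,\pi_2,\pi_3$. It has an edge with label $c$ from each $v$ to $\pi_cv$. A
\textsl{pattern} is a finite connected rooted graph with directed edges labelled $1,2,3$,
in which at most one edge of each label enters or leaves any vertex. An
\textsl{embedding} of a pattern in $Y$ is an injection that preserves the root and the
labelled edges. There is at most one embedding.

Let $\cB$ be the set of binary strings of some fixed length, and let
$\beta:\Omega\to\cB$ be a uniformly random function. A \textsl{base algorithm} receives
$\beta(o)$ and makes quantum queries $(b,s)$, where $b\in\cB$ and $s$ is one of the six
symbols $\pi_c^{\pm1}$. The answer is $\beta(sv)$ if $\beta^{-1}(b)=\{v\}$ for some $v$,
and is $b$ otherwise. The algorithm ends with a name $b$, and we say that it
\textsl{finds} $v$ if $\beta^{-1}(b)=\{v\}$.

\begin{lemma}\label{lem:local}
Fix a base algorithm with $q\ge1$ queries. For each Schreier graph $Y$, there is a
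nonnegative measure $\mu_Y$ on $\Omega$, of total mass at most $1$, such that the
following hold.
\begin{enumerate}[(i)]
\item For every $A\subseteq\Omega$, the probability of finding a vertex of $A$ is within
$9q|\Omega|/\sqrt{|\cB|}$ of $\mu_Y(A)$.
\item There are real numbers $c(H,w)$, independent of $Y$, such that
$\mu_Y(v)=\sum c(H,w)$. The sum is over those patterns $H$ with at most $2q$ edges and a
marked vertex $w$ that embed in $Y$ with $w$ mapped to $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each vertex a register with basis $\cB\cup\{\bot\}$, initially in the state
$\ket\bot$. Let $F$ be the reflection that exchanges $\ket\bot$ with the uniform
superposition over $\cB$. To \textsl{read} $v$, we apply $F$ to its register, add the
contents to the answer register (doing nothing for $\bot$), and apply $F$ again. To
\textsl{look up} $b$, we use one flag qubit for each vertex, and flip the flag of $v$ if
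the register of $v$ is in the state $F\ket b$.

We run the algorithm as follows. First read $o$. For a query $(b,s)$, take fresh flags
and look up $b$. If exactly one flag is raised, at $v$, then read $sv$; otherwise add $b$
to the answer register. Then look up $b$ again with the same flags. At the end, look up
the output name with fresh flags and measure them. After conjugation by $F$, the vertex
registers hold a uniform superposition over all $\beta$ and act only as controls. So this
reproduces the original experiment exactly.

Now modify each look-up to test for $\ket b$ in place of $F\ket b$. Let $\mu_Y(v)$ be the
probability that $v$ alone is flagged at the end of the modified experiment. Since
$\|F\ket b-\ket b\|=\sqrt{2/|\cB|}$, each of the $2q+1$ look-ups changes by at most
$3|\Omega|/\sqrt{|\cB|}$ in operator norm. This proves (i).

For (ii), expand the modified experiment as a sum over sequences of basis states. A
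register can leave $\bot$ only when it is read, and a flag can be flipped only at a
register that is not $\bot$. So, along any sequence, each vertex that is read is either
$o$ or a neighbour $sv$ of a vertex $v$ that was read earlier. The edges used form a
pattern with at most $q$ edges, which contains every vertex that is read or flagged. The
sequence occurs for $Y$ if and only if these edges belong to $Y$. Its amplitude does not
otherwise depend on $Y$, and is unchanged when the vertices are renamed. The probability
$\mu_Y(v)$ is a sum over pairs of sequences with the same final state. We obtain (ii) by
grouping the pairs according to the union of their two patterns.
\end{proof}

\subsection{Two expanders}

We will need the following variant of an interpolation bound of Zhandry \cite{Zha12}.

\begin{lemma}\label{lem:interp}
Let $h$ be a real polynomial of degree at most $D\ge1$, with $|h(1/n)|\le1$ for all
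integers $n\ge D$. Then $|h(x)-h(0)|\le64D^3x$ for $0\le x\le1/(8D^3)$.
\end{lemma}

\begin{proof}
Let $A=8D^3$. For $1\le j\le D$, let $n_j=\lceil A/j^2\rceil$ and $\eta_j=Dj^2/A\le1/8$.
Since $|i^2-j^2|\ge i$ for $i\ne j$, we have
\[
n_j\le(1+\eta_j)\frac A{j^2},\qquad
|n_i-n_j|\ge(1-\eta_j)\frac{A|i^2-j^2|}{i^2j^2}.
\]
Let $\ell_j$ be the Lagrange polynomials for the nodes $1/n_j$. The smallest node is
$1/A$, so for $0\le x\le1/A$,
\[
|\ell_j(x)|\le|\ell_j(0)|=\prod_{i\ne j}\frac{n_j}{|n_i-n_j|}
\le e^{3D\eta_j}\frac{2(D!)^2}{(D-j)!\,(D+j)!}\le2e^{3j^2/(8D)-j^2/(2D)}\le2.
\]
By continuity, $|h(0)|\le1$. So the polynomial $(h(x)-h(0))/x$ has absolute value at most
$2n_j$ at $1/n_j$. Its degree is less than $D$, and hence it is bounded on $[0,1/A]$ by
$4\sum_jn_j\le8A$.
\end{proof}

Let $\bar\pi_1,\bar\pi_2,\bar\pi_3$ be independent uniform permutations of $[n]$. Let
$\epsilon_1,\dots,\epsilon_n$ be independent bits, each equal to $1$ with probability
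$p$. The Schreier graph $Y(n,p)$ has vertex set $[n]\times\mathbb Z_2$, root $(1,0)$, and
\[
\pi_1(y,i)=(\bar\pi_1y,i),\qquad\pi_2(y,i)=(\bar\pi_2y,i),\qquad
\pi_3(y,i)=(\bar\pi_3y,i+\epsilon_y).
\]
We call $i$ the \textsl{side} of $(y,i)$, and we call the Schreier graph on $[n]$ the
\textsl{quotient}.

\begin{proposition}\label{prop:base}
There is an absolute constant $C_0$ with the following property. Let $q\ge1$,
$p=1/(200q)$, $n\ge C_0q^3$ and $|\cB|\ge(1800qn)^2$. Then a base algorithm with $q$
queries finds a vertex on side $1$ of $Y(n,p)$ with probability at most $3/100$.
\end{proposition}

\begin{proof}
Keep the algorithm, $\cB$ and $p$ fixed, and let $n>2q$ vary. Let $\rho_n\in[0,1]$ be the
expected $\mu_Y$-measure of side $1$, for $Y=Y(n,p)$.

Consider a marked pattern $(H,w)$ from Lemma \ref{lem:local}. Split the event that it
embeds with $w$ on side $1$ according to the sides of its vertices, and according to
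which of its vertices have the same image in the quotient. Each nonempty case prescribes
some of the bits $\epsilon_y$, and requires a pattern $\bar H$ to embed in the quotient.
Suppose that $\bar H$ has $v$ vertices and $e_c$ edges with label $c$. Then
$v-1\le e\le2q$, where $e=e_1+e_2+e_3$. The probability of this case is a number
independent of $n$, multiplied by
\[
\frac{(n-1)\cdots(n-v+1)}{\prod_cn(n-1)\cdots(n-e_c+1)}
=\frac{x^{e-v+1}\prod_{j<v}(1-jx)}{\prod_c\prod_{j<e_c}(1-jx)},\qquad x=\frac1n.
\]
Hence $\rho_n=h(1/n)/g(1/n)$, where $g(x)=\prod_{j<2q}(1-jx)^3$ and $h$ is a polynomial of
degree at most $8q$. Since $0<g(1/n)\le1$, Lemma \ref{lem:interp} applies to $h$ with
$D=8q$.

We now bound $h(0)=\lim_n\rho_n$. With probability tending to $1$, the ball of radius
$2q+1$ about the root of the quotient is a tree, and then so is the corresponding ball in
$Y$. In this case, Lemma \ref{lem:local}(ii) shows that $\mu_Y$ is a fixed measure on the
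reduced words of length at most $2q$. In particular, this measure is independent of the
bits $\epsilon_y$. Each such word ends on side $1$ with probability at most $2qp$. As the
measure is nonnegative and has mass at most $1$, we find that $h(0)\le2qp=1/100$.

For $n\ge C_0q^3$, with $C_0$ large, it follows that
\[
\rho_n\le\frac{1/100+64(8q)^3/n}{1-6q^2/n}\le\frac2{100}.
\]
The error in Lemma \ref{lem:local}(i) adds at most $1/100$.
\end{proof}

\subsection{Subdivisions}

Let $Y_\ell$ be obtained from $Y=Y(n,p)$ by replacing each edge with a path of length
$\ell$, and adding loops to make the graph $d$-regular. It has at most $6n\ell$ vertices.

\begin{lemma}\label{lem:relax}
Let $p=1/(200q)$ and $n\ge C_0q^3$, with $C_0$ sufficiently large. With probability at
least $98/100$, the graph $Y_\ell$ is connected and has relaxation time $O(q\ell^2)$.
\end{lemma}

\begin{proof}
By Friedman's theorem \cite{Fri}, the $4$-regular graph generated by two independent
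uniform permutations has second eigenvalue at most $2\sqrt3+o(1)$, with probability
tending to $1$. Also $pn\ge C_0/200$. So, with probability at least $98/100$, the graph
generated by $\bar\pi_1,\bar\pi_2$ has second eigenvalue at most $7/2$, and at least
$pn/2$ of the bits equal $1$. Assume that both of these hold.

Let $h$ be a function on $Y_\ell$. Let $\cD$ and $\cD_Y$ be the sums of the squared
differences of $h$ over the edges of $Y_\ell$ and of $Y$. Then $\cD=d\ip{h}{Lh}$ and
$\cD_Y\le\ell\cD$. Let $h_i$ be the mean of $h$ on side $i$ of $Y$. The eigenvalue bound
gives $\sum_{y,i}(h(y,i)-h_i)^2\le2\cD_Y$. There are at least $pn/2$ disjoint edges from
side $0$ to side $1$, and summing over them gives $\frac{pn}2(h_0-h_1)^2\le9\cD_Y$. Hence
\[
\sum_{v\in Y}(h(v)-h_0)^2\le(4+36/p)\cD_Y=O(q\ell)\cD.
\]
If $z$ lies on a subdivided edge starting at $v$, then $(h(z)-h(v))^2$ is at most $\ell$
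times the contribution of that path to $\cD$. Summing over $z$, we obtain
$\sum_z(h(z)-h_0)^2=O(q\ell^2)\cD$.
\end{proof}

\begin{theorem}\label{thm:lower}
For all $N$ and $t$ larger than a constant,
\[
\mathsf Q(N,t)=\Omega\bigl(\min\{t,N^{1/5}t^{2/5},N\}\bigr).
\]
This holds even if the names have length $O(\log N)$.
\end{theorem}

\begin{proof}
Let $q,\ell\ge1$ be integers. Take $p=1/(200q)$ and $n=\lceil C_0q^3\rceil$, and take
$\cB$ as small as Proposition \ref{prop:base} allows. By Lemma \ref{lem:relax}, there is a
constant $C$ such that, with probability at least $97/100$, the function $\beta$ is
injective and $Y_\ell$ is connected, with at most $Cq^3\ell$ vertices and relaxation time
at most $Cq\ell^2$. Suppose that some sampler with $T$ queries works under this promise.
We will show that $T\ge q\ell/250$.

When $\beta$ is injective, the answers to base queries are given by three permutations of
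$\cB$, which we also call $\pi_c$. For any three such permutations, consider the
subdivision of the whole graph on $\cB$. We name its vertices $(b,c,i)$, for $b\in\cB$,
$1\le c\le3$ and $0\le i\le\ell$, where both $(b,c,0)$ and $(b,c,\ell)$ mean $b$. We add
isolated vertices to make the number of names a power of two. The component of $\beta(o)$
is then the component of the root in $Y_\ell$.

For each $j\in[\ell]$, we can assign these names so that the $i$th edge of each path joins
\[
(b,c,i-1)\ \text{ to }\ (b,c,i)\quad\text{if $i\ne j$},\qquad
(b,c,j-1)\ \text{ to }\ (\pi_cb,c,j)\quad\text{if $i=j$}.
\]
Choose $j$ uniformly, permute all the names by a uniformly random permutation, and run the
sampler. A query to an arc on a $j$th edge can be answered with two base queries, and all
other queries need none. Because of the random permutation, the renamed graph, its start
vertex and the positions of its arcs along their paths are jointly independent of $j$.
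Define the \textsl{weight} of the simulation to be the sum, over the controlled base
queries, of the squared norm of the component in which the control is on. For each fixed
triple of permutations, the expected weight is at most $2T/\ell$.

Fix $j$, the renaming and the start vertex. Let $z$ denote the triple of permutations, let
$\Psi_z$ be the final state of the simulation, and let $u_z$ be the direct sum of the
components in which the control is on, taken just before each base query. Inner products
change only at these queries, so \eqref{eq:gram} holds, and $\|u_z\|^2$ is the weight. By
Lemma \ref{lem:convert}, we can replace the simulation with a base algorithm that makes
$q$ queries, at an expected error of at most $2\sqrt{2T/(q\ell)}$.

This base algorithm decodes the sampler's output as $(b,c,i)$ and returns $b$. Thus it
returns an end of the path containing the sampled vertex. At least a third of the vertices
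of $Y_\ell$ lie on paths with label $1$ or $2$ on side $1$. Proposition \ref{prop:base}
therefore gives
\[
\frac{97}{100}\Bigl(\frac13-\frac1{10}\Bigr)-2\sqrt{\frac{2T}{q\ell}}\le\frac3{100},
\]
and so $T\ge q\ell/250$. The names used have length $O(\log(2q\ell))$.

Finally, let $N'=N/C\ge1$ and $t'=t/C\ge1$, and choose
\[
(q,\ell)=\begin{cases}
(\lfloor t'\rfloor,\,1)&\text{if $t'\le N'^{1/3}$;}\\
(\lfloor(N'^2/t')^{1/5}\rfloor,\,\lfloor(t'^3/N')^{1/5}\rfloor)&\text{if $N'^{1/3}<t'\le N'^2$;}\\
(1,\,\lfloor N'\rfloor)&\text{if $t'>N'^2$.}
\end{cases}
\]
In each case, $q^3\ell\le N'$, $q\ell^2\le t'$ and
$q\ell\ge\frac14\min\{t',N'^{1/5}t'^{2/5},N'\}$.
\end{proof}

Taking $N=t^3$ settles the black-box form of Richter's conjecture.

\begin{corollary}\label{cor:richter}
For no $\varepsilon>0$ is there a quantum algorithm that samples an almost uniform vertex
of every $6$-regular graph with $t^{1-\varepsilon}(m+\log N)^{O(1)}$ queries.\qed
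\end{corollary}

A step of the Szegedy walk of such a graph, or of its lazy version, can be implemented
with $O(1)$ queries. So the corollary covers every algorithm that is built from these
steps and from operations that do not depend on the graph.

\section{Further directions and open problems}\label{sec:open}

Our bounds differ by logarithmic factors. In particular, when $N$ is much larger than
$t^3$, the random walk uses $O(t\log N)$ queries and we have only proved that $\Omega(t)$
are needed.

\begin{openprob}
Is $\mathsf Q(N,t)=\Theta(t\log N)$ when $N$ is sufficiently large in terms of $t$?
\end{openprob}

Corollary \ref{cor:richter} says nothing about algorithms that use an explicit description
of the chain. It shows that a quadratic speed-up for a particular family must use more
than the spectral gap and local access to the graph.

\subsection*{Weighted chains}

The lower bound applies to any class of reversible chains that contains our examples. The
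upper bound uses the degree in an essential way in Lemma \ref{lem:resistance}, which fails
when edges can have very small weights.

\begin{openprob}
What is the quantum query complexity of sampling from a reversible Markov chain, in terms
of its relaxation time and its smallest stationary probability?
\end{openprob}

\subsection*{Gate complexity}

The unitary $W$ behind Lemma \ref{lem:implement} is obtained from an equality of Gram
matrices, and we have not given a circuit for it.

\begin{openprob}
Can the bound of Theorem \ref{thm:upper} be attained in running time, up to factors
polynomial in $m$, given quantum access to a stored list of seeds?
\end{openprob}

\end{document}
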